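\documentclass[11pt,a4paper]{article}
\usepackage[margin=28mm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{qn}[thm]{Question}
\newcommand{\FA}{{\rm A}}
\newcommand{\FS}{{\rm B}}
\newcommand{\VN}{{\rm VN}}
\newcommand{\cD}{{\mathcal D}}
\newcommand{\cF}{{\mathcal F}}
\newcommand{\cM}{{\mathcal M}}
\newcommand{\cA}{{\mathcal A}}
\newcommand{\Ex}{{\mathbb E}}
\newcommand{\Prob}{{\mathbb P}}
\newcommand{\bbZ}{{\mathbb Z}}
\newcommand{\PSL}{{\rm PSL}_2({\mathbb R})}
\newcommand{\norm}[1]{\lVert#1\rVert}
\DeclareMathOperator{\Ad}{Ad}
\renewcommand{\labelenumi}{(\alph{enumi})}

\title{On isomorphisms of Fourier algebras:\\ almost affine maps and commensurability}
\author{Claude}
\date{Autonomous unpublished manuscript}

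\begin{document}
\maketitle

\begin{abstract}
If two Fourier algebras $\FA(G)$ and $\FA(H)$ are isometrically isomorphic then so are the groups [Walter, JFA 1972]. Isomorphisms of arbitrary norm are understood when the groups are amenable and the isomorphism is completely bounded [Ilie--Spronk, JFA 2005]. We remove both hypotheses when $H$ is finitely generated: every algebra isomorphism $\FA(G)\to\FA(H)$ is induced by a map which, outside a set of mean zero, is affine or anti-affine on each coset of a finite-index subgroup. This solves the isomorphism problem for finitely generated groups that are commensurably co-Hopfian or are non-trivial free products. For instance, lattices in a centre-free simple Lie group other than $\PSL$ have isomorphic Fourier algebras precisely when they are abstractly commensurable and have equal covolume. The main tool is an invariant mean on an algebra containing all bounded Fourier multipliers.

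\bigskip\noindent
MSC2020: 43A30, 43A22 (primary); 43A07, 46L54, 22E40 (secondary)
\end{abstract}

\section{Introduction}

\subsection{Background context}
Eymard's Fourier algebra $\FA(G)$ is a commutative Banach algebra whose spectrum is the locally compact group $G$ and whose dual is the group von Neumann algebra $\VN(G)$ \cite{Ey}. Walter \cite{Wa} showed that the algebra and its norm together determine $G$. The algebra alone carries less information, since $\FA(G)\cong\FA(G_0)^n$ whenever $G_0$ is an open subgroup of index $n$. By Gelfand theory, every algebra isomorphism $\FA(G)\to\FA(H)$ is bounded and has the form $u\mapsto u\circ\alpha$ for a homeomorphism $\alpha:H\to G$.

\begin{qn}\label{q:main}
What form must $\alpha$ take? For which pairs of groups is $\FA(G)\cong\FA(H)$?
\end{qn}

This is the invertible case of the homomorphism problem for Fourier algebras, which is surveyed in \cite[Section 4]{Sp}. We study it for discrete groups, where continuity of $\alpha$ gives no information.

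\subsection{Known results on homomorphisms}
Cohen \cite{Co} proved that for abelian groups, all homomorphisms from $\FA(G)$ to the Fourier--Stieltjes algebra $\FS(H)$ come from piecewise affine maps. Ilie and Spronk \cite{IS} extended this to completely bounded homomorphisms with $G$ amenable; see also \cite{Da}. For general groups, Pham \cite{Ph} described the contractive homomorphisms, and Kuznetsova and Roydor \cite{KR} showed that Walter's theorem persists for isomorphisms of distortion sufficiently close to~$1$.

Spronk conjectured in \cite[Conjecture 4.8]{Sp} that for amenable $G$ one can drop complete boundedness, provided that anti-affine pieces are also allowed. The method of \cite{Co,IS} does not apply here, because it tensors the homomorphism with an identity map. Without amenability there is a further difficulty: any permutation of an infinite free subset of a group, extended by the identity, induces an automorphism of the Fourier algebra, by a theorem of Leinert \cite{Le}. A general description of $\alpha$ must therefore allow an exceptional set.

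\subsection{New results}
Groups are discrete unless we say otherwise. Our first result supplies the right notion of an exceptional set. The \emph{diagonal} of a bounded linear operator $S$ on $\FA(H)$ is the function $d_S(h)=(S\delta_h)(h)$. Let $\cD(H)\subseteq\ell^\infty(H)$ be the algebra generated by all diagonals. It contains every bounded multiplier of $\FA(H)$, and in particular contains $\FS(H)$. A subset of $H$ is \emph{periodic} if it is a union of cosets of a finite-index subgroup.

\begin{thm}[An invariant mean]\label{t:mean}
Let $H$ be finitely generated.
\begin{enumerate}
\item $\cD(H)$ has a unique left-invariant mean $m$. It is also invariant under right translations and inversion.
\item For each $\varphi\in\cD(H)$ there is an almost periodic $u\in\FS(H)$ with $m(|\varphi-u|^2)=0$. If $\varphi$ is an indicator function, then $u$ is the indicator function of a periodic set.
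\end{enumerate}
\end{thm}

Haagerup, Knudby and de Laat \cite{HKL} obtained an invariant mean on the \emph{completely} bounded multipliers from their weak almost periodicity. Bounded multipliers need not be weakly almost periodic \cite[Remark 3.5]{HKL}, and they form a strictly larger algebra for every countable non-amenable group \cite{FM}.

A set is \emph{null} if it lies in some $E$ with $1_E\in\cD(H)$ and $m(1_E)=0$, and ``almost every'' refers to null sets. These sets form a proper translation-invariant ideal, which contains all cosets of infinite-index subgroups. If $H$ is amenable, they have measure zero for every invariant mean on $\ell^\infty(H)$.

An injection $\alpha:H\to G$ is \emph{admissible} if composition with $\alpha$ maps $\FA(G)$ into $\FA(H)$, and push-forward along $\alpha$ (extending by zero) maps $\FA(H)$ into $\FA(G)$. A bijection is admissible precisely when it induces an isomorphism. Our main theorem says that such maps have, almost everywhere, the form that Spronk predicted for amenable groups.

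\begin{thm}[Structure of isomorphisms]\label{t:structure}
Let $H$ be finitely generated, let $G$ be any group, and let $\alpha:H\to G$ be admissible. Then $H$ has a finite-index subgroup $H_0$ with the following property. For each $x\in H$ there are $a\in G$, a sign $\pm$ and an injective homomorphism $\theta:H_0\to G$ such that
\[
\alpha(xh)=(a\theta(h))^{\pm1}\quad\text{for almost every }h\in H_0 .
\]
\end{thm}

We turn to the second half of Question~\ref{q:main}. A group is \emph{commensurably co-Hopfian} if none of its finite-index subgroups is isomorphic to one of its infinite-index subgroups \cite{SW}. Examples include polycyclic groups and, by \cite{St}, fundamental groups of closed aspherical manifolds.

\begin{thm}[The rigid case]\label{t:rigid}
Let $H$ be finitely generated and commensurably co-Hopfian. For any group $G$, the following are equivalent.
\begin{enumerate}
\item $\FA(G)$ and $\FA(H)$ are isomorphic as algebras.
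\item There are partitions $H=\bigsqcup_{i=1}^n x_iH_i$ and $G=\bigsqcup_{i=1}^n y_iG_i$ into cosets of finite-index subgroups, with $H_i\cong G_i$ for all $i$.
\end{enumerate}
If isomorphic finite-index subgroups of $H$ always have equal index, then these conditions hold if and only if $G$ and $H$ have isomorphic subgroups of the same finite index.
\end{thm}

At the other extreme are groups that contain a copy of $H_0*\bbZ$ for one of their finite-index subgroups $H_0$. All non-trivial free products except the infinite dihedral group are of this kind.

\begin{thm}[The flexible case]\label{t:flexible}
Let $G$ and $H$ be finitely generated, and suppose that $H_0*\bbZ$ embeds in $H$ for some finite-index subgroup $H_0\leq H$. Then $\FA(G)\cong\FA(H)$ if and only if each of the two groups has a finite-index subgroup that embeds in the other.
\end{thm}

The ``if'' part adapts a decomposition argument of Arias \cite{Ar} for free groups. Together, the two theorems classify the Fourier algebras of lattices.

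\begin{cor}\label{c:lattices}
Let $G$ and $H$ be lattices in a connected, non-compact simple Lie group with trivial centre. If both are non-cocompact lattices in $\PSL$, then $\FA(G)\cong\FA(H)$. In every other case, $\FA(G)\cong\FA(H)$ if and only if $G$ and $H$ are abstractly commensurable and have the same covolume.
\end{cor}

Thus the Fourier algebra, as an abstract algebra, determines the genus of a closed orientable hyperbolic surface but not the rank of a non-abelian free group. We do not obtain a classification for all finitely generated groups; see Section~\ref{s:end}.

The paper is organized as follows. After the preliminaries, Section~\ref{s:model} uses long random walks to build a semicircular system on which every bounded operator acts through its diagonal. This replaces complete boundedness. We deduce Theorem~\ref{t:mean} in Section~\ref{s:mean}, Theorem~\ref{t:structure} in Section~\ref{s:structure}, and the classification results in Section~\ref{s:class}.

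\section{Preliminaries}

\subsection{Notation and conventions}
We write $\lambda$ for the left regular representation, $\tau$ for the canonical trace, $\norm{\cdot}_p$ for the associated $L^p$-norms, and $\langle x,y\rangle=\tau(y^*x)$. Schatten norms of scalar matrices are denoted by $\norm{\cdot}_{S^p}$. Probability measures on groups are always finitely supported; every mean on $\ell^\infty(X)$ is a weak$^*$ limit of such measures on $X$.

The \emph{kernel} of a normal (that is, weak$^*$-continuous) linear map $T:\VN(H)\to\VN(G)$ is $k_T(h,g)=\langle T\lambda(h),\lambda(g)\rangle$. It satisfies
\begin{equation}\label{eq:row}
\sum_{g\in G}|k_T(h,g)|^2\leq\norm{T}^2 .
\end{equation}
We identify an operator $S$ on $\FA(H)$ with its adjoint, so that $d_S(h)=k_S(h,h)$. Translations, inversion and complex conjugation are isometries of $\FA(H)$, while restriction to a subgroup and extension by zero are contractions. Hence all these operations preserve the class of diagonals. Similarly, if $L\leq H$ and $\theta:L\to G$ is an injective homomorphism, then $z\mapsto k_T(xzy,a\theta(z)b)$ is a diagonal on $L$ for any $x,y\in H$ and $a,b\in G$.

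\subsection{Random walks}
Let $H$ be finitely generated and not virtually abelian. The subgroup $Z$ of elements with finite conjugacy class has infinite index, because a finitely generated group whose conjugacy classes are all finite has centre of finite index. Let $L\leq H$ have finite index, and let $\mu$ be a symmetric probability measure whose support generates $L$ and contains~$e$.

\begin{lem}\label{l:crossing}
Let $y,y'$ be independent, with laws $\mu^{*\ell},\mu^{*\ell'}$. As $\min(\ell,\ell')\to\infty$,
\[
\sup_{b_1,\dots,b_4\in H}\Prob\bigl[\,y\,b_1\,y'\,b_2\,y^{-1}b_3\,y'^{-1}b_4=e\,\bigr]\to0 .
\]
\end{lem}

\begin{proof}
Tointon \cite{To} showed that $\mu^{*\ell}(xM)\to0$, uniformly over $x\in L$ and infinite-index subgroups $M\leq L$. The set of $y'$ with $b_1y'b_2\in Z$ lies in a coset of $Z\cap L$. For any other $y'$, the solutions $y$ lie in a coset of the centralizer of $b_1y'b_2$ in $L$, which has infinite index.
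\end{proof}

\subsection{Free Wick products}\label{ss:wick}
The following facts can be found in \cite[Section 5]{BS}. Let $\cA$ be a set with a finitely supported measure $\nu$ and a measure-preserving involution $l\mapsto\bar l$. On the full Fock space over $\ell^2(\cA,\nu)$, let $V_l$ be the creation isometry for the normalized point mass at $l$. For $f:\cA^n\to\mathbb C$ put
\[
W_n(f)=\sum_{r=0}^n\sum_{l\in\cA^n}f(l)\,\nu^{n}(l)^{1/2}\;V_{l_1}\cdots V_{l_r}V^*_{\bar l_{r+1}}\cdots V^*_{\bar l_n},
\]
where $\nu^n$ is the product measure. These operators span a $*$-algebra on which the vacuum state is a faithful trace, and $\langle W_n(f),W_{n'}(f')\rangle=\delta_{nn'}\int f\overline{f'}\,d\nu^n$. The product is given by
\begin{equation}\label{eq:product}
W_n(f)W_{n'}(f')=\sum_{r=0}^{\min(n,n')}W_{n+n'-2r}(f\frown_r f'),
\end{equation}
where $(f\frown_rf')(l,l')=\int f(l,t_1,\dots,t_r)f'(\bar t_r,\dots,\bar t_1,l')\,d\nu^r(t)$. Mixed moments are given by the Gaussian Wick formula restricted to non-crossing pairings. Finally, since the $V_l$ have orthogonal ranges,
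\begin{equation}\label{eq:cuts}
\norm{W_n(f)}\leq\sum_{r=0}^n\norm{f}_{[r]},
\end{equation}
where $\norm{f}_{[r]}$ is the norm of the integral operator $\ell^2(\nu^{n-r})\to\ell^2(\nu^r)$ with kernel $f$.

\section{A semicircular model for bounded operators}\label{s:model}

Let $H$, $L$ and $\mu$ be as in Lemma~\ref{l:crossing}, and put $\nu_N=N^{-1}\sum_{\ell=1}^N\mu^{*\ell}$. All limits in $N$ are taken along a fixed free ultrafilter.

Fix $d\geq0$ and $c_1,\dots,c_d\in H$, which may depend on $N$, and put $c_j=e$ for $j\leq0$. A \emph{letter} is an element $(j,h)$ of $\cA=\{-d,\dots,d\}\times L$, and $j$ is its \emph{label}. We set
\[
\nu(j,h)=\nu_N(h),\qquad\overline{(j,h)}=(-j,h^{-1}),\qquad v(j,h)=c_jhc_{-j}^{-1}.
\]
Then $v(\bar l)=v(l)^{-1}$. For a word $l\in\cA^n$ put $v(l)=v(l_1)\cdots v(l_n)$. Call the word \emph{unbroken} if its first label is $\geq0$, its last label is $\leq0$, and all other labels are $0$. In that case the constants $c_j$ occur only at the two ends of $v(l)$.

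Functions $f$ on $\cA^n$ may depend on $N$, but are assumed to be uniformly bounded. By \eqref{eq:product}, the sequences $W_n(f)$ span a $*$-subalgebra of a tracial ultraproduct. Let $\cF$ be the von Neumann algebra that they generate.

Now take centred jointly Gaussian variables $(\xi_l)_{l\in\cA}$ on a probability space $\Omega_N$, with $\xi_{\bar l}=\overline{\xi_l}$ and $\Ex\,\xi_l\overline{\xi_{l'}}=\delta_{ll'}\nu(l)$. Using ordinary Wick products, define
\[
I_n(f)=\sum_{l\in\cA^n}f(l)\;{:}\xi_{l_1}\cdots\xi_{l_n}{:}\;\lambda(v(l)).
\]
Let $\cM$ be the tracial ultraproduct of the algebras $L^\infty(\Omega_N)\mathbin{\overline\otimes}\VN(H)$. Part (a) of the next result is an asymptotic freeness statement of the kind introduced by Voiculescu \cite{Vo}.

\begin{prop}\label{p:model}
Let $Y_N$ be a $*$-polynomial in the $I_n(f)$, and let $W\in\cF$ be the same polynomial in the $W_n(f)$. Let $Y_N^\flat$ be obtained by truncating the singular values of $Y_N$ at $\norm{W}$.
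\begin{enumerate}
\item $\Ex\norm{Y_N-Y_N^\flat}_p^p\to0$ for all $p<\infty$, and $W\mapsto(Y_N^\flat)$ extends to a trace-preserving embedding $\cF\subseteq\cM$.
\item Let $T:\VN(H)\to\VN(G)$ be normal. Then ${\rm id}\otimes T$ induces a map of norm at most $\norm{T}$ between the tracial ultraproducts. If $Y_N=I_n(f)$, then $\Ex\norm{T(Y_N-Y_N^\flat)}_2^2\to0$.
\end{enumerate}
\end{prop}

\begin{proof}
By Wick's formula, a mixed moment of the $I_n(f)$ is a sum over pairings, in which paired positions carry letters $l$ and $\bar l$. Each term is the integral of a bounded function over the event that the whole word has value $e$. For a non-crossing pairing this event always occurs. For a crossing pairing its measure tends to $0$: condition on everything except two pairs that cross, and apply Lemma~\ref{l:crossing}. So the $*$-moments of $Y_N$ converge to those of $W$. This gives the first claim in (a), and the second follows by H\"older's inequality.

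For (b), the noncommutative Grothendieck inequality for separately normal forms \cite{Ha} provides a normal positive functional $\psi$ with $\norm{Tx}_2^2\leq\psi(x^*x+xx^*)$. Hence $\Ex\norm{TD_N}_2^2\to0$ whenever the operators $\Ex(D_N^*D_N+D_ND_N^*)$ are uniformly bounded and have trace tending to $0$. This applies to bounded null sequences, proving the first claim. It also applies to $D_N=Y_N-Y_N^\flat$. Indeed, $D_N^*D_N\leq Y_N^*Y_N$ and $D_ND_N^*\leq Y_NY_N^*$, and the expectations of both right-hand sides have norm at most $n!\,(2d+1)^n\norm{f}_\infty^2$.
\end{proof}

Given an injective homomorphism $\theta:L\to G$ and constants $c'_1,\dots,c'_d\in G$, define $v'$ and $I'_n$ in the same way, starting from $v'(j,h)=c'_j\theta(h)(c'_{-j})^{-1}$ and using the same Gaussian variables.

\begin{lem}\label{l:pairing}
Let $T:\VN(H)\to\VN(G)$ be normal, and let $f$ be supported on unbroken words. Suppose either that $f'$ is also supported on unbroken words, or that $G=H$ and $v'=v$. Then
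\[
\lim_N\Ex\langle TI_n(f),I'_{n'}(f')\rangle=\delta_{nn'}\lim_N\int f(l)\overline{f'(l)}\,k_T(v(l),v'(l))\,d\nu^n(l).
\]
\end{lem}

\begin{proof}
The expectation vanishes unless $n=n'$, when it equals
\[
\sum_{\pi\in S_n}\int f(l)\overline{f'(l^\pi)}\,k_T(v(l),v'(l^\pi))\,d\nu^n(l).
\]
Here $l^\pi$ is the permuted word. Fix $\pi\neq{\rm id}$ and fix the labels; we show that this term tends to~$0$.

Generate the group coordinates of $l$ by choosing $n$ independent uniform lengths in $\{1,\dots,N\}$ and cutting a string $\Sigma$ of independent $\mu$-steps into consecutive blocks of those lengths. Since $l$ is unbroken, $v(l)$ depends only on $\Sigma$. Conditionally on $\Sigma$ (which includes its total length), choose the cut points again independently, to get a second word $\tilde l$. By \eqref{eq:row} and the Cauchy--Schwarz inequality,
\[
\Ex\,|k_T(v(l),v'(l^\pi))|\leq\norm{T}\;\Prob\bigl[v'(l^\pi)=v'(\tilde l^\pi)\bigr]^{1/2}.
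\]

The two sets of cuts divide $\Sigma$ into $2n-1$ segments. After scaling by $N$, the cut points and the total length have an absolutely continuous limit law. Hence the length of the shortest segment tends to infinity in probability. Given all the cut points, the segments are independent random walks.

Both $l^\pi$ and $\tilde l^\pi$ list these segments in some order, and the two orders differ. To see this, choose $i$ such that block $i+1$ does not immediately follow block $i$ in $l^\pi$. The two segments adjoining that cut lie in a single block of $\tilde l$, so in $\tilde l^\pi$ the second does immediately follow the first. Some two segments therefore occur in opposite orders in the two lists. Conditioning on the other segments turns $v'(l^\pi)=v'(\tilde l^\pi)$ into an equation of the form in Lemma~\ref{l:crossing}. Its coefficients lie in $H$: this is clear if $v'=v$, while if $l^\pi$ is unbroken we cancel the two end constants and apply $\theta^{-1}$.
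\end{proof}

\begin{cor}\label{c:multiplier}
For each $\varphi\in\cD(H)$ there is a linear map $M_\varphi:\cF\to\cF$ such that
\[
M_\varphi W_n(f)=W_n\bigl((\varphi\circ v)f\bigr)
\]
whenever $f$ is supported on unbroken words. Its norm is at most a constant $C_\varphi$ that depends only on $\varphi$. If $\varphi=d_S$, we may take $C_\varphi=\norm{S}$.
\end{cor}

\begin{proof}
For $\varphi=d_S$, compose the map on $\cM$ induced by $S$ with the conditional expectation onto $\cF$. The formula follows from Proposition~\ref{p:model} and Lemma~\ref{l:pairing}, as the $W_{n'}(f')$ have dense span in $L^2(\cF)$. For general $\varphi$, take linear combinations of compositions of these maps.
\end{proof}

\section{An invariant mean on the algebra of diagonals}\label{s:mean}

We keep the notation of Section~\ref{s:model}. Define means $m_n=\lim_N\nu_N^{*n}$ on $\ell^\infty(L)$, and let $m_L$ be a weak$^*$ cluster point, as $k\to\infty$, of
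\begin{equation}\label{eq:logmean}
\Bigl(\sum_{j=1}^k\frac1j\Bigr)^{-1}\sum_{j=1}^k\frac{m_{2j-1}}{j}.
\end{equation}
Let $\mathbf 1$ denote the indicator of the words whose labels are all $0$. The element $s=W_1(\mathbf 1)$ is semicircular, with spectrum $[-2,2]$. By \eqref{eq:product} we have $W_n(\mathbf 1)=U_n(s)$, where the Chebyshev polynomial $U_n$ is defined by $U_n(2\cos t)=\sin((n+1)t)/\sin t$. In particular $\norm{U_n(s)}=n+1$.

\subsection{A trace-norm inequality}
Let $\varphi\in\cD(H)$, let $T:\VN(H)\to\VN(G)$ be normal, and let $\theta:L\to G$ be an injective homomorphism with graph $\Lambda$. Write
\[
w(h,g)=\varphi(h)k_T(h,g),\qquad \hat z=(z,\theta(z)),\qquad C=C_\varphi\norm{T}.
\]

\begin{prop}\label{p:trace}
For $k,n\geq1$ and elements $p_1,\dots,p_k,q_1,\dots,q_k$ of $H\times G$, which may depend on $N$,
\[
\lim_N\int\bigl\lVert[w(p_i\hat zq_j)]_{i,j}\bigr\rVert_{S^1}\,d\nu_N^{*(n+2)}(z)\leq Ck\Bigl(1+\frac{2\sqrt k}{n+1}\Bigr).
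\]
\end{prop}

\begin{proof}
Take $d=2k$, $(c_i,c'_i)=p_i$ and $(c_{k+j},c'_{k+j})=q_j^{-1}$. For each $N$ and $z\in L$, choose a contractive matrix $[t_{ij}(z)]$ such that $\sum_{i,j}t_{ij}(z)w(p_i\hat zq_j)$ is the trace norm in question. Define $f$ on $\cA^{n+2}$ by
\[
f\bigl((i,h_0),(0,h_1),\dots,(0,h_n),(-k-j,h_{n+1})\bigr)=t_{ij}(h_0\cdots h_{n+1})\qquad(1\leq i,j\leq k),
\]
and by $0$ on all other words. For $1\leq r\leq n+1$ we have $\norm{f}_{[r]}\leq1$, since $f$ is then a contraction-valued kernel between two probability spaces. The two remaining terms in \eqref{eq:cuts} are at most $\sqrt k$. Hence
\begin{equation}\label{eq:upper}
\norm{W_{n+2}((\varphi\circ v)f)}\leq C_\varphi(n+1+2\sqrt k).
\end{equation}

Let $A$ and $B$ be the images under $I'_1$ of the indicators of the label sets $\{1,\dots,k\}$ and $\{-k-1,\dots,-2k\}$, and let $s'=I'_1(\mathbf 1)$. These three random operators are independent, and $\Ex A^*A=\Ex BB^*=k1$. Given a real polynomial $Q=\sum_r\beta_rU_r$, put $X=AQ(s')B$. Factoring $Q(s')$ as a product of two elements with $L^2$-norm $\norm{Q(s')}_1^{1/2}$ gives
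\[
\lim_N\Ex\norm{X}_1\leq k\lim_N\Ex\norm{Q(s')}_1=k\norm{Q(s)}_1 .
\]
Here we used Proposition~\ref{p:model}(a) and the fact that $s'$ is the image of $I_1(\mathbf 1)$ under $\theta$. For the same reason, $X-\sum_r\beta_rAI'_r(\mathbf 1)B\to0$ in $L^2$. By independence, $AI'_r(\mathbf 1)B$ is $I'_{r+2}$ applied to the indicator of the words with labels $(i,0,\dots,0,-k-j)$. Lemma~\ref{l:pairing} now shows that
\[
\lim_N\Ex\langle TI_{n+2}((\varphi\circ v)f),X\rangle
\]
is $\beta_n$ times the limit to be estimated. By \eqref{eq:upper} and Proposition~\ref{p:model}(b), its modulus is at most $C(n+1+2\sqrt k)\,k\norm{Q(s)}_1$. Finally, the supremum of $|\beta_n|/\norm{Q(s)}_1$ over all $Q$ is $\norm{U_n(s)}=n+1$.
\end{proof}

In particular, for fixed $p_i$ and $q_j$ we have
\begin{equation}\label{eq:trace}
m_L\bigl(z\mapsto\norm{[w(p_i\hat zq_j)]}_{S^1}\bigr)\leq Ck .
\end{equation}
We compare this with the usual lower bound for triangular matrices. The Hilbert matrix $[1/(j-i)]_{i\neq j}$ has norm at most $\pi$. So if a real $k\times k$ matrix $M$ has entries $\geq a$ above the diagonal and $\leq b$ below it, where $a>b$, then
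\begin{equation}\label{eq:triangle}
\norm{M}_{S^1}\geq\frac{a-b}{\pi}\sum_{i<j}\frac1{j-i}\sim\frac{a-b}{\pi}\,k\log k .
\end{equation}
The result is a substitute for Grothendieck's double limit criterion.

\begin{lem}\label{l:swap}
Suppose that $w$ is real-valued. Let $X,Y\subseteq H\times G$ satisfy $X\Lambda=X$ and $\Lambda Y=Y$, and let $m'$ and $m''$ be means on $\ell^\infty(X)$ and $\ell^\infty(Y)$. Then
\[
\inf_{p\in X}m''\bigl(w(p\,\cdot)\bigr)\leq\sup_{q\in Y}m'\bigl(w(\cdot\,q)\bigr).
\]
\end{lem}

\begin{proof}
If not, choose $a>b$ strictly between the two sides. Fix $k$, and apply Proposition~\ref{p:trace} with $n=k$, choosing for each $N$ elements $p_i,q_j$ that nearly maximize the integral. We obtain a single probability measure $\sigma$ on $\Lambda$ such that
\[
\bigl\lVert[w(\kappa_i*\sigma*\kappa'_j)]\bigr\rVert_{S^1}\leq3Ck
\]
for all point masses $\kappa_i,\kappa'_j$ on $H\times G$, where $w(\kappa)$ means $\int w\,d\kappa$. By convexity the same holds for all probability measures. Choose $\kappa_1,\kappa'_1,\kappa_2,\kappa'_2,\dots$ in turn, with $\kappa_i$ close to $m'$ and $\kappa'_j$ close to $m''$. Each choice involves finitely many functions, so we can make the entries $\geq a$ for $i<j$ and $\leq b$ for $i>j$. For large $k$ this contradicts \eqref{eq:triangle}.
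\end{proof}

\subsection{Invariance}
Now take $L=H$, and write $m=m_H$. The next argument shows that a function in $\cD(H)$ cannot detect the first step of a long random walk. The model case is the first-letter projection on a free group, which is bounded on $L^p$ for $1<p<\infty$ \cite{MR} but not on $L^\infty$.

\begin{prop}\label{p:invariant}
On $\cD(H)$, the mean $m$ is invariant under inversion and under left and right translations.
\end{prop}

\begin{proof}
Each $m_n$ is invariant under inversion. It therefore suffices to show that $m(\varphi(g\,\cdot))=m(\varphi)$ for $\varphi\in\cD(H)$ and $g$ in the support of $\mu$. Take $d=0$. The measure $N^{-1}\sum_{\ell=1}^{N-1}\delta_g*\mu^{*\ell}$ has density at most $1/\mu(g)$ with respect to $\nu_N$. Let $f$ be this density minus its integral. Since $\int f\,d\nu_N=0$, formula \eqref{eq:product} gives $W_1(f)U_r(s)=W_{r+1}(f\otimes\mathbf 1)$. So for $n\geq1$,
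\[
\langle M_\varphi U_n(s),W_1(f)U_r(s)\rangle=\delta_{r,n-1}\,b_n,\quad\text{where } b_n=m_n(\varphi(g\,\cdot))-m_n(\varphi).
\]
Thus $x\mapsto W_1(f)^*M_\varphi x$, followed by the conditional expectation onto $W^*(s)$, is a bounded map $R$ on $L^\infty[-2,2]$ with $RU_n=b_nU_{n-1}$.

Consider $P_k=\sum_{j=1}^k(-1)^{j-1}U_{2j-1}/j$. Then
\[
P_k(2\cos t)\sin t=\sum_{j=1}^k\frac{(-1)^{j-1}\sin 2jt}{j}.
\]
These partial sums of the sawtooth series are uniformly bounded, and they vanish at $0$ and $\pi$. Their derivatives $1-(-1)^k\cos((2k+1)t)/\cos t$ are uniformly bounded near those two points. Hence $\sup_k\norm{P_k}_\infty<\infty$. Since $U_{2j-2}(0)=(-1)^{j-1}$, it follows that
\[
(RP_k)(0)=\sum_{j=1}^k\frac{b_{2j-1}}{j}
\]
is bounded in $k$. The result now follows from \eqref{eq:logmean}.
\end{proof}

\subsection{The proof of Theorem \ref{t:mean}}

If $H$ is virtually abelian, then $\VN(H)$ is subhomogeneous and every bounded map into it is completely bounded. The diagonal of a completely bounded map is a multiplier, so $\cD(H)=\FS(H)$ by amenability. The existence and uniqueness of $m$, and the existence of $u$, are then classical. We prove these statements when $H$ is not virtually abelian, and treat indicator functions at the end.

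\medskip\noindent\emph{Uniqueness.}
Take $G=H$, $T={\rm id}$ and $\theta={\rm id}$, and identify $\Lambda$ with $H$. Given a left-invariant mean $m''$ on $\cD(H)$, extend it to $\ell^\infty(H)$. Lemma~\ref{l:swap}, with $X=Y=\Lambda$ and $m'=m$, gives $m''(\varphi)\leq m(\varphi)$ for all real $\varphi\in\cD(H)$. Hence $m''=m$, proving (a).

By symmetry, $m$ is also the only right-invariant mean. As a measure on the spectrum of the uniform closure of $\cD(H)$, it is therefore ergodic for both actions. So the only left- or right-invariant vectors in $L^2(m)$ are the constants.

\medskip\noindent\emph{The almost periodic part.}
Let $bH$ be the Bohr compactification. The trigonometric polynomials lie in $\cD(H)$, and their closure in $L^2(m)$ is $L^2(bH)$. Let $u$ be the orthogonal projection of $\varphi$ onto this subspace. For a trigonometric polynomial $\chi$ and any $x_i,y_j\in H$, invariance and \eqref{eq:trace} give
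\[
|m(\varphi\bar\chi)|=\frac1{k^2}\Bigl|m\Bigl(z\mapsto\sum_{i,j}(\varphi\bar\chi)(x_izy_j)\Bigr)\Bigr|\leq C_\varphi\sup_z\frac1k\norm{[\chi(x_izy_j)]}_{S^\infty}.
\]
Let the $x_i$ and the $y_j$ equidistribute in $bH$. The right-hand side then tends to $C_\varphi$ times the norm of convolution by $\chi$ on $L^2(bH)$. Hence $u\in\FA(bH)$. Restricting to $H$ gives an almost periodic function with
\begin{equation}\label{eq:norm}
\norm{u}_{\FS(H)}\leq C_\varphi .
\end{equation}

\medskip\noindent\emph{The remainder.}
Put $\psi=\varphi-u\in\cD(H)$ and $\psi_x=\psi(x\,\cdot)$. Every finite-dimensional left-invariant subspace of $L^2(m)$ consists of trigonometric polynomials. Indeed, if an orthonormal basis $F$ satisfies $F(x\,\cdot)=\pi(x)F$, then $\pi^{-1}F$ is left-invariant and hence constant. So $\psi$ generates a representation with no finite-dimensional subrepresentation, and $0$ lies in the closed convex hull of the vectors $\psi_x\otimes\overline{\psi_x}$. Given $\varepsilon>0$, we can therefore find $x_1,\dots,x_k$ with
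\[
\frac1{k^2}\sum_{i,i'}|m(\psi_{x_i}\overline{\psi_{x_{i'}}})|^2<\varepsilon .
\]
Let $M_z=k^{-1}[\psi(x_izy_j)]$. Then
\[
m\bigl(\norm{M_z}_{S^4}^4\bigr)=\frac1{k^2}\sum_{i,i'}\Bigl\lVert\frac1k\sum_j(\psi_{x_i}\overline{\psi_{x_{i'}}})(\cdot\,y_j)\Bigr\rVert^2_{L^2(m)} .
\]
By the mean ergodic theorem for right translations, we can choose the $y_j$ to make this less than $\varepsilon$. (Repeat entries so that both lists have the same length.) H\"older's inequality and \eqref{eq:trace} now give
\[
m(|\psi|^2)=m\bigl(\norm{M_z}_{S^2}^2\bigr)\leq m\bigl(\norm{M_z}_{S^1}\bigr)^{2/3}m\bigl(\norm{M_z}_{S^4}^4\bigr)^{1/3}\leq C_\psi^{2/3}\varepsilon^{1/3}.
\]
Thus $m(|\psi|^2)=0$.

Finally, for any $H$, if $\varphi^2=\varphi$ then $m(|u^2-u|)=0$. So $u$ is the indicator of a clopen subset of $bH$, and such a set is a union of cosets of an open subgroup.\hfill$\square$

\medskip
By uniqueness, the invariant mean of a finite-index subgroup is the normalized restriction of that of $H$. For a coset $D$ of such a subgroup we write $m(E\mid D)=m(E\cap D)/m(D)$.

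We also record a version, modulo null sets, of Rosenthal's theorem for abelian groups \cite{Ro}.

\begin{cor}
If $H$ is finitely generated, then the hull of any complemented closed ideal in $\FA(H)$ differs from a periodic set by a null set.
\end{cor}

\begin{proof}
The diagonal of a bounded projection onto the ideal is $0$ on the hull and $1$ elsewhere.
\end{proof}

\section{The structure of admissible maps}\label{s:structure}

Let $\alpha:H\to G$ be admissible, with $H$ finitely generated. By the closed graph theorem and duality, there is a normal map $T:\VN(H)\to\VN(G)$ with $T\lambda(h)=\lambda(\alpha(h))$. It has a normal left inverse $T'$ that annihilates $\lambda(g)$ for $g\notin\alpha(H)$. Let $K\geq1$ bound both norms. The kernel $k_T$ is the indicator function of the graph $\Gamma$ of $\alpha$.

Put $\alpha^\pm(h)=\alpha(h)^{\pm1}$; both maps are admissible. A \emph{piece} of sign $\pm$ is a coset $xL$ of a finite-index subgroup such that $\alpha^\pm(xh)=a\theta(h)$ for almost every $h\in L$, where $a\in G$ and $\theta:L\to G$ is a homomorphism. Since $\alpha$ is injective, so is $\theta$. A finite-index coset contained in a piece is again a piece. We must show that finitely many pieces cover $H$.

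Suppose first that $H$ is virtually abelian. Then $T'$ is completely bounded, so $\alpha^{-1}:\alpha(H)\to H$ is piecewise affine by the theorem of Ilie and Spronk. A map is piecewise affine exactly when its graph lies in the coset ring \cite{IS,Da}, so $\alpha$ is piecewise affine too. As infinite-index cosets are null, the result follows. For the rest of this section, $H$ is not virtually abelian.

\subsection{Differences that occur frequently}
For $(g,\gamma)\in H\times G$ let
\[
E^\pm(g,\gamma)=\{t\in H:\alpha^\pm(gt)=\gamma\,\alpha^\pm(t)\}.
\]
The indicator of $E^+(g,\gamma)$ is the diagonal of $x\mapsto T'(\lambda(\gamma)^*T(\lambda(g)x))$, and similarly for $E^-$. By Theorem~\ref{t:mean} and \eqref{eq:norm}, each $E^\pm(g,\gamma)$ agrees almost everywhere with a periodic set whose indicator has norm at most $K^2$ in $\FS(H)$. Put $\delta=1/(8K^2)$.

\begin{prop}\label{p:popular}
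Let $L\leq H$ have finite index, and let $x_1,\dots,x_k\in H$ with $k\geq16K^2$. Then there are $i\neq j$, a sign and $\gamma\in G$ such that $m\bigl(E^\pm(x_ix_j^{-1},\gamma)\mid x_jL\bigr)\geq\delta$.
\end{prop}

\begin{proof}
\emph{Step 1: a fourth moment.}
Let $h=(h_1,\dots,h_n)$ have independent finitely supported coordinates in $H$, and let $h'$ be an independent copy. For $J\subseteq\{1,\dots,n\}$, let $h_J$ be the ordered product that uses $h'_i$ for $i\in J$ and $h_i$ otherwise. Put
\[
\rho_\alpha(J)=\Prob\bigl[\alpha(h_1\cdots h_n)\,\alpha(h_J)^{-1}\alpha(h'_1\cdots h'_n)\,\alpha(h_{J^c})^{-1}=e\bigr].
\]
Let $\zeta_i=\sum_x\xi_{i,x}\lambda(x)$, where the $\xi_{i,x}$ are independent circular complex Gaussians of variance $\Prob[h_i=x]$. Wick's formula gives $\Ex\norm{T(\zeta_1\cdots\zeta_n)}_4^4=\sum_J\rho_\alpha(J)$. Both $T$ and $T'$ are contractive on $L^2$, so by interpolation
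\begin{equation}\label{eq:four}
K^{-2}\sum_J\rho_{\rm id}(J)\leq\sum_J\rho_\alpha(J)\leq K^2\sum_J\rho_{\rm id}(J).
\end{equation}
For the $n+1$ initial segments $J$ we have $\rho_{\rm id}(J)=1$. For any other $J$ there is $i\notin J$ with $i+1\in J$, and the word defining $\rho_{\rm id}(J)$ contains $h_i,h_{i+1},h_i^{-1},h_{i+1}^{-1}$ in this order.

\emph{Step 2: rectangles.}
We claim that there is a finite set $F\subseteq L$ with the following property. For any probability measures $\kappa,\kappa'$ on $H$, there are $z\in F$ and a sign such that
\begin{equation}\label{eq:box}
\Prob\bigl[\alpha^\pm(xzy)\alpha^\pm(x'zy)^{-1}=\alpha^\pm(xzy')\alpha^\pm(x'zy')^{-1}\bigr]\geq2\delta,
\end{equation}
where $x,x'\sim\kappa$ and $y,y'\sim\kappa'$ are independent.

Fix $n\geq6K^2$, and then $M\geq n$ with $K^2(M+2)(n/M)^2\leq1$. Apply Step 1 to the $M$ variables $xz_1,z_2,\dots,z_{M-1},z_My$, where the $z_i$ are independent random walks on $L$ of length $\ell$. By Lemma~\ref{l:crossing} we can fix $\ell$, independently of $\kappa$ and $\kappa'$, so that $\sum_J\rho_{\rm id}(J)\leq M+2$. Then $\sum_J\rho_\alpha(J)\leq K^2(M+2)$. Let $F$ be the support of $z_1\cdots z_M$.

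Choose $n-1$ of the $M-1$ gaps uniformly at random, and multiply out the variables between them to form $n$ blocks. If membership of $J$ changes at two or more gaps, then $J$ is a union of blocks with probability at most $(n/M)^2$. So for some choice of blocks, such unions contribute at most $1$ to the sum of $\rho_\alpha$. On the other hand, \eqref{eq:four} for the $n$ blocks shows that all unions of blocks together contribute at least $(n+1)/K^2$. The empty and full sets contribute at most $2$. One of the remaining $2(n-1)$ initial or final segments therefore satisfies $\rho_\alpha(J)\geq1/(4K^2)=2\delta$.

As $\rho_{\alpha^-}(J)=\rho_\alpha(J^c)$, we may suppose that $J$ is an initial segment, after choosing the sign. Let $A_z$ be the $\VN(G)$-valued matrix with entries $(\kappa(x)\kappa'(y))^{1/2}\lambda(\alpha^\pm(xzy))$. Then $\rho_{\alpha^\pm}(J)$ is an average of terms $({\rm Tr}\otimes\tau)(A_{t_1}A_{t_2}^*A_{t_3}A_{t_4}^*)$ with all $t_i\in F$. By H\"older's inequality, $\norm{A_z}_4^4\geq2\delta$ for some $z\in F$. This is \eqref{eq:box}.

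\emph{Step 3: passing to the mean.}
Let $\kappa$ be uniform on the list $x_1,\dots,x_k$. The left-hand side of \eqref{eq:box} is the average over $i,j$ of the squared $\ell^2(G)$-norm of
\[
\gamma\mapsto\kappa'\{y:x_jzy\in E^\pm(x_ix_j^{-1},\gamma)\}.
\]
As $\kappa'\to m_L$, these finitely many vectors converge weakly to $\gamma\mapsto m(E^\pm(x_ix_j^{-1},\gamma)\mid x_jL)$. By Mazur's theorem we may assume that they converge in norm. Each limit has $\ell^1$-norm at most $1$, so its squared $\ell^2$-norm is at most its largest entry. The terms with $i=j$ contribute at most $1/k\leq\delta/2$, and the result follows.
\end{proof}

\subsection{Existence of pieces}
We use Sanders's quantitative idempotent theorem \cite[Theorem 1.2]{Sa}: an integer-valued function on a finite group is a sum of at most $R$ signed indicator functions of cosets, where $R$ depends only on a bound for its Fourier algebra norm.

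\begin{prop}\label{p:exists}
Every coset of a finite-index subgroup of $H$ contains a piece.
\end{prop}

\begin{proof}
The map $h\mapsto\alpha(xh)$ on a finite-index subgroup is again admissible, so it suffices to find one piece in $H$.

Apply Sanders's theorem in finite quotients of $H$. There is $R=R(K)$ such that each $1_{E^\pm(p)}$, for $p\in H\times G$, is almost everywhere a sum of at most $R$ signed indicators of finite-index cosets. For every finite-index coset $D$, the number
\[
e^\pm_D(p)=1-m(E^\pm(p)\mid D)
\]
therefore lies in the countable compact set
\[
\Delta=\Bigl\{1-\sum_{i=1}^R\frac{\epsilon_i}{n_i}:\epsilon_i\in\{0,\pm1\},\ n_i\in\mathbb N\Bigr\}.
\]
Choose $0<\eta\leq t<1$ with $\Delta\cap(t,t+\eta]=\emptyset$, and then $r$ with $R/r\leq\eta\delta/2$. Let $H_1$ be the intersection of all subgroups of index at most $r$. It is normal, and has finite index because $H$ is finitely generated.

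Discarding the cosets of index greater than $r$, we see that each $E^\pm(p)$ is within measure $\eta\delta/2$ of a union of cosets of $H_1$. If $m(E^\pm(p))\geq\delta$, then this union has measure at least $\delta/2$. Hence in that case $e_D^\pm(p)\leq\eta$ for some $D\in H/H_1$.

For $D\in H/H_1$, let $\Lambda_D^\pm$ be the subgroup generated by $\{p\in H_1\times G:e_D^\pm(p)\leq\eta\}$. On $H_1\times G$, invariance of $m$ gives
\[
e_D^\pm(p^{-1})=e_D^\pm(p),\qquad e_D^\pm(pq)\leq e_D^\pm(p)+e_D^\pm(q).
\]
Since $e_D^\pm$ takes no value in $(t,t+\eta]$, induction on word length shows that $e_D^\pm\leq t$ on all of $\Lambda_D^\pm$. Now $E^\pm(g,\gamma)$ is empty if exactly one of $g,\gamma$ is the identity. So $\Lambda_D^\pm$ is the graph of an injective homomorphism defined on a subgroup of $H_1$.

One of these finitely many domains has finite index. Otherwise we could choose $x_1,x_2,\dots$ in $H_1$ inductively so that no $x_ix_j^{-1}$ with $i\neq j$ lies in any of them, contradicting Proposition~\ref{p:popular} with $L=H$. Replacing $\alpha$ by $\alpha^-$ if necessary, we have found a finite-index subgroup $L$ and an injective homomorphism $\theta:L\to G$ whose graph $\Lambda$ satisfies
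\[
\inf_{p\in\Lambda}m(E^+(p))\geq\frac{1-t}{|H:H_1|}>0 .
\]

Apply Lemma~\ref{l:swap} with $w=1_\Gamma$, $X=\Lambda$ and $Y=H\times G$. Take $m'=m_L$, and let $m''$ be the image of $m$ under $h\mapsto(h,\alpha(h))$. Then $m''(w(p\,\cdot))=m(E^+(p))$. So there is $(x,b)\in H\times G$ for which $\{h\in L:\alpha(hx)=\theta(h)b\}$ has positive mean. By Theorem~\ref{t:mean}(b), this set contains almost all of a finite-index coset $D'$. Then $D'x$ is a piece.
\end{proof}

\subsection{Finitely many pieces suffice}
Two homomorphisms from finite-index subgroups of $H$ to $G$ have the same \emph{germ} if they agree on a finite-index subgroup.

\begin{lem}\label{l:germs}
The homomorphisms associated with pieces have only finitely many germs.
\end{lem}

\begin{proof}
Otherwise there are $k\geq16K^2$ pieces of one sign, say $+$, with distinct germs. After shrinking them, we may write them as $x_iL$, with $\alpha(x_ih)=a_i\theta_i(h)$ for almost every $h\in L$.

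Replacing $x_i$ by $x_ig$, where $g\in L$, leaves $\theta_i$ unchanged and replaces $\Ad(a_i)\circ\theta_i$ by $\Ad(a_i)\circ\theta_i\circ\Ad(g)$. These maps have different germs for $g$ in different cosets of $Z$, and $Z$ has infinite index. So we may assume that the germs of the $\Ad(a_i)\circ\theta_i$ are also distinct.

Let $i\neq j$. Up to a null set, $x_jh\in E^+(x_ix_j^{-1},\gamma)$ means that $a_i\theta_i(h)=\gamma a_j\theta_j(h)$. This confines $h$ to one coset of the equalizer of $\theta_i$ and $\theta_j$. For $E^-$ the equation is $a_i\theta_i(h)=a_j\theta_j(h)\gamma^{-1}$, which confines $h$ to one coset of the equalizer of $\Ad(a_i)\circ\theta_i$ and $\Ad(a_j)\circ\theta_j$. Both equalizers have infinite index, contradicting Proposition~\ref{p:popular}.
\end{proof}

Let $\widehat H$ be the profinite completion of $H$, which is metrizable. We identify periodic subsets of $H$ with clopen subsets of $\widehat H$.

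\begin{lem}\label{l:closed}
The union in $\widehat H$ of all pieces with a given sign and germ is closed.
\end{lem}

\begin{proof}
Suppose that the sign is $+$, and let $\theta:L\to G$ be an injective representative of the germ, with graph $\Lambda$. For each coset $p\Lambda$, the projection of $\Gamma\cap p\Lambda$ to $H$ agrees almost everywhere with a periodic set $O(p\Lambda)$, by Theorem~\ref{t:mean}. These sets are pairwise disjoint, and their union is the set in the statement. We show that only finitely many are non-empty.

If not, choose $p_n=(x_n,a_n)$ in distinct cosets of $\Lambda$, with $x_n\in O_n=O(p_n\Lambda)$. Choose finite-index normal subgroups $L_n$ of $H$ with $L_n\leq L$ and $x_nL_n\subseteq O_n$. Passing to a subsequence, we may assume that all $x_n$ lie in one left coset of $L$, and that there is $x_\infty\in\widehat H$ with $x_j\equiv x_\infty$ modulo $L_i$ whenever $j>i$. Put $y_j=x_{j+1}^{-1}x_j\in L$. Then
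\[
x_iy_j\in x_iL_i\quad(i<j),\qquad x_iy_j\in x_jL_j\quad(i>j).
\]
Fix $k$ and let $L'=L_1\cap\dots\cap L_k$. For $z\in L'$ and $i,j\leq k$, the point $x_izy_j$ lies in $O_i$ if $i<j$ and outside $O_i$ if $i>j$. So for almost every $z\in L'$, the matrix $[1_\Gamma(p_i\hat z\hat y_j)]$ has entries $1$ above the diagonal and $0$ below it. But \eqref{eq:trace}, applied to $L'$, bounds its mean trace norm by $Kk$. For large $k$ this contradicts \eqref{eq:triangle}.
\end{proof}

\begin{proof}[The proof of Theorem \ref{t:structure}]
The union of all pieces is dense in $\widehat H$ by Proposition~\ref{p:exists}, and closed by Lemmas \ref{l:germs} and~\ref{l:closed}. Thus the pieces form an open cover of $\widehat H$. Take a finite subcover, and let $H_0$ be the intersection of the corresponding subgroups.
\end{proof}

\section{Applications to the isomorphism problem}\label{s:class}

\begin{proof}[The proof of Theorem \ref{t:rigid}]
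If (b) holds, then $\FA(H)\cong\bigoplus_i\FA(H_i)\cong\bigoplus_i\FA(G_i)\cong\FA(G)$.

Conversely, let $\alpha:H\to G$ induce an isomorphism. By Theorem~\ref{t:structure}, $H$ is partitioned into cosets $C_1,\dots,C_n$ of a subgroup $H_0$, and outside a null set $E$ the map $\alpha$ agrees with affine or anti-affine bijections $\beta_i:C_i\to D_i$. Each $D_i$ is a left coset of a subgroup $G_i\cong H_0$.

Let $G'$ be any finitely generated subgroup of $G$ containing every $D_i$. The restriction of $\alpha^{-1}$ to $G'$ is admissible, so Theorem~\ref{t:structure} applies to it. Let $\theta':G'_0\to H$ be any of the resulting homomorphisms. The group $G_i\cap G'_0$ is isomorphic to a finite-index subgroup of $H$, so by hypothesis $\theta'(G_i\cap G'_0)$ has finite index in $H$. Hence $\theta'(G'_0)$ has finite index in $H$, and $G_i$ has finite index in $G'$.

All the affine and anti-affine maps involved are therefore bijections between finite-index cosets of $H$ and $G'$. Such maps preserve null sets in both directions. The sets $\alpha(C_i\setminus E)$ are disjoint and make up almost all of the $D_i$, so the intersections $D_i\cap D_j$ with $i\neq j$ are null. Also, $\alpha^{-1}$ sends almost every point of $G'$ outside $E$, so $G'\setminus\bigcup_iD_i$ is null. A periodic null set is empty, and hence $G'=\bigsqcup_iD_i$. Since $G'$ was arbitrary, $G=\bigsqcup_iD_i$, proving (b).

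Finally, suppose that isomorphic finite-index subgroups of $H$ have equal index. Then $G_1\cong H_0$ has the same property. Given an isomorphism $\vartheta:G_1\to G_i$, the groups $G_1\cap G_i$ and $\vartheta^{-1}(G_1\cap G_i)$ have equal index in $G_1$. Thus $G_1\cap G_i$ has the same index in $G_1$ as in $G_i$, and $|G:G_1|=|G:G_i|$. As the $D_i$ partition $G$, this common index is $n=|H:H_0|$. Conversely, isomorphic subgroups of equal finite index give partitions as in (b).
\end{proof}

\begin{proof}[The proof of Theorem \ref{t:flexible}]
The ``only if'' part follows by applying Theorem~\ref{t:structure} to $\alpha$ and $\alpha^{-1}$. For the converse we use Pe\l czy\'nski's decomposition method, as in \cite{Ar}. For $Y\subseteq H$, write $\FA(Y)$ for the ideal of functions in $\FA(H)$ supported on $Y$.

The conjugates of $H_0$ by elements of $\bbZ$ in $H_0*\bbZ$ generate their free product. So $H$ contains a free product $P=P_1*P_2*\cdots$ of copies of $H_0*H_0$. Let $X$ be a non-trivial coset of the first factor of $H_0*H_0$, let $X_n$ be its copy in $P_n$, and put $Y=\bigcup_nX_n$. Then $Y$ consists of the words of length one whose image under the folding homomorphism $P\to H_0*H_0$ lies in $X$. The projection onto words of length one in a reduced free product is completely bounded \cite{RX}, so $1_Y$ is a multiplier of $\FA(H)$.

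The shift $P_n\to P_{n+1}$ is an injective endomorphism of $P$ that maps $Y$ onto $Y\setminus X_1$. Hence $\FA(Y)\cong\FA(Y)\oplus\FA(H_0)$. Adding $\FA(H\setminus Y)$ gives $\FA(H)\cong\FA(H)\oplus\FA(H_0)$, and repeating this $|H:H_0|$ times gives $\FA(H)\cong\FA(H)^2$.

Now suppose that each group has a finite-index subgroup that embeds in the other. Choose a finite-index normal subgroup $H_1$ of $H$ that embeds in $G$. It contains a free product of infinitely many copies of some finite-index subgroup of $H_0$. So $G$ contains a free product of infinitely many copies of one of its own finite-index subgroups, and as above $\FA(G)\cong\FA(G)^2$. Moreover, $\FA(G)$ is a direct summand of some power of $\FA(H)$, and hence of $\FA(H)$. Writing $\FA(H)\cong\FA(G)\oplus B$, we obtain
\[
\FA(H)\cong\FA(G)^2\oplus B\cong\FA(G)\oplus\FA(H).
\]
By symmetry the last algebra is also isomorphic to $\FA(G)$.
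\end{proof}

\begin{proof}[The proof of Corollary \ref{c:lattices}]
Lattices in connected Lie groups are finitely generated. Non-cocompact lattices in $\PSL$ are virtually non-abelian free groups, so Theorem~\ref{t:flexible} gives the first statement.

Otherwise we may suppose that $H$ is not of this kind. Then every discrete subgroup of the Lie group that is isomorphic to a finite-index subgroup of $H$ is a lattice, with the same covolume as that subgroup. For $\PSL$ this follows from \cite{St} and the Gauss--Bonnet formula. For the other simple groups it follows from Prasad's theorem \cite{Pr2} that such a discrete subgroup is a lattice, together with Mostow--Prasad--Margulis rigidity (see \cite{Pr1}). Both hypotheses of Theorem~\ref{t:rigid} therefore hold. Finally, isomorphic finite-index subgroups of $G$ and $H$ have equal covolume, so their indices agree exactly when the covolumes of $G$ and $H$ do.
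\end{proof}

\section{Concluding remarks and questions}\label{s:end}

Theorem~\ref{t:structure} holds for every finitely generated group, but it gives no information on the null set. An isomorphism can send that set onto most of $G$, and this is why Theorems \ref{t:rigid} and~\ref{t:flexible} have different conclusions. Some groups, such as $\bbZ\wr\bbZ$, satisfy the hypotheses of neither theorem.

\begin{qn}
Are conditions (a) and (b) of Theorem~\ref{t:rigid} equivalent for every finitely generated amenable group $H$?
\end{qn}

The isomorphisms constructed in Section~\ref{s:class} are completely bounded, as are their inverses. So for the groups treated there, isomorphic Fourier algebras are completely isomorphic, although a given isomorphism need not be completely bounded.

\begin{qn}
If $\FA(G)\cong\FA(H)$, is there always an algebra isomorphism between them that is a complete isomorphism?
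\end{qn}

Finite generation was used for the uniformity in Lemma~\ref{l:crossing}, which fails for the group of finitary permutations of $\mathbb N$, and again in Section~\ref{s:structure}.

\begin{qn}
Do Theorems \ref{t:mean} and \ref{t:structure} hold for all discrete groups?
\end{qn}

\end{document}
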